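\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\e{{\rm e}}
\def\p{\partial}
\def\L{\Lambda}
\def\tr{{\rm tr}\,}
\def\dist{{\rm dist}}
\def\dd{{\rm d}}
\def\ii{{\rm i}}
\def\HH{{\mathbb H}}
\def\WW{{\mathbb W}}
\def\OO{{\mathcal O}}
\def\Ot{\widetilde{\mathcal O}}
\def\sA{{\mathsf A}}
\def\sB{{\mathsf B}}
\def\sC{{\mathsf C}}
\def\sD{{\mathsf D}}
\def\sQ{{\mathsf Q}}
\def\sR{{\mathsf R}}
\def\sX{{\mathsf X}}
\def\sY{{\mathsf Y}}
\def\sZ{{\mathsf Z}}

\theoremstyle{plain}
\newtheorem{thm}{THEOREM}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\theoremstyle{remark}
\newtheorem{remarks}[thm]{REMARKS}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\numberwithin{equation}{section}

\begin{document}

\title[Local entropy of interacting fermions in a constant magnetic field]{An area law without constant term for the local ground-state entropy of the interacting Fermi gas in a constant magnetic field}
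\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spinless fermions in the Euclidean plane which are subject to a perpendicular constant magnetic field and interact through a smooth radial pair potential of finite range. No lattice approximation, Landau-level projection, or ultraviolet cutoff is made. The chemical potential lies between two arbitrary consecutive Landau levels. The coupling constant is small, of either sign, and independent of all length scales. We prove that the von Neumann entropy of the infinite-area ground state, reduced to a scaled smooth region $L\L$, equals $\sigma L|\p\L|+\OO(L^{-1/30})$ as $L\to\infty$. The coefficient $\sigma>0$ does not depend on $\L$ and tends to that of the ideal gas as the coupling tends to zero. Thus the interacting gas obeys a precise area law, and its topological entanglement entropy vanishes. At zero coupling the second statement confirms, for the von Neumann entropy, a conjecture of Leschke, Sobolev, and Spitzer.
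\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the ground state of a planar many-particle system with an energy gap. The von Neumann entropy of its substate in a large, smooth, simply connected region $L\L$ is expected to behave as
\be\label{KP}
S(L\L)=\sigma L|\p\L|-\gamma+o(1)\,,\quad L\to\infty\,.
\ee
The first term is the area law. The constant $\gamma$ is the topological entanglement entropy of Kitaev and Preskill \cite{KP} and of Levin and Wen \cite{LW}. It should vanish for an integer quantum Hall state, whether or not the particles interact.

For the ideal Fermi gas in a constant magnetic field the first term is understood. For the lowest Landau level its coefficient was found by Rodr\'{\i}guez and Sierra \cite{RS1} and established by Charles and Estienne \cite{CE}. Leschke, Sobolev, and Spitzer \cite{LSS} treated any number of filled levels and all R\'enyi entropies, with the error $o(L)$. Their result has been extended to perturbed one-particle Hamiltonians \cite{Pf} and to the half-plane \cite{PS}. Two problems were left open in \cite{LSS}. One is to find the precise asymptotics in the presence of interactions, which the authors regarded as out of reach. The other is to show that the entropy has no constant term. They verified this for polynomials in place of the entropy function and conjectured it for the entropies.

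For interacting particles, the general results concern upper bounds on lattices. Such bounds hold for gapped spin chains \cite{Ha}, are stable along gapped paths \cite{VMV}, and have recently been derived in two dimensions from a gap alone \cite{OA}. They use finite-dimensional local Hilbert spaces and do not give asymptotic formulas. The continuum poses an additional obstacle. The Lieb--Robinson bounds of \cite{GNRS,BD} require a regularized interaction, and the dynamics of an unregularized pair potential does not even preserve the CAR algebra \cite{Si}.

The constant term is delicate already on lattices. There are topologically trivial gapped states with a ``spurious'' non-zero constant \cite{ZH,WDC}, and in general only an inequality survives \cite{KLLRS}. For translation-invariant stabilizer codes the spurious part can be removed by a suitable choice of regions \cite{HLW}. Kim, Kitaev, and Ranard \cite{KKR} treat \eqref{KP} as heuristic and propose a different definition of $\gamma$. We are not aware of a proof of \eqref{KP} for any interacting continuum gas.

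In the present paper we prove \eqref{KP}, with $\gamma=0$, for the weakly interacting Fermi gas in a constant magnetic field. The proof has three steps. In the first step we construct the ground state, also for position-dependent couplings and slightly deformed metrics. We use the exponential ansatz of Kirkwood and Thomas \cite{KT}, along the lines of its lattice versions in \cite{DK,Ya}, together with a localized frame as in \cite{BD}. Here the Pauli principle takes the place of an ultraviolet cutoff. In the second step we show that the entropy of an arbitrary set responds to such perturbations with a second difference of order $3/2$. This rests on a second-order variant of the continuity argument of Alicki, Fannes, and Winter \cite{AF,Wi}. In the third step we regard the bending of a boundary curve as a perturbation of the metric. Its first-order effect cancels when inside and outside are exchanged, as Grover, Turner, and Vishwanath argued heuristically \cite{GTV}. To add up the contributions of different arcs, we derive approximate forms of the two axioms of the entanglement bootstrap \cite{SKK} from Euclidean invariance and strong subadditivity. We then switch the interaction off on a ring, in the spirit of the circuit deformations in \cite{KLLRS}.

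The outcome is Theorem \ref{main}. It solves both problems of \cite{LSS} for the von Neumann entropy, smooth regions, and weak smooth interactions of finite range.

\section{Setting the stage and the main result}

Let $B>0$, $\mathbf A(q):=(q_2,-q_1)B/2$ for $q\in\R^2$, and $\Pi:=-\ii\nabla-\mathbf A$. The Landau Hamiltonian on ${\rm L}^2(\R^2)$ is
\[
{\rm H}:=\Pi^2=B\sum_{j=0}^\infty(2j+1){\rm P}_j\,.
\]
The integral kernel of the projection ${\rm P}_j$ is the product of $\exp(-B\|q-q'\|^2/4)$, a polynomial in $\|q-q'\|^2$, and a magnetic phase factor. We fix an integer $\nu\ge0$ and a chemical potential $\mu$ with $(2\nu+1)B<\mu<(2\nu+3)B$, and put ${\rm P}:={\rm P}_0+\dots+{\rm P}_\nu$.

Let $\mathcal H$ be the Fock space of particles and holes over the Fermi sea ${\rm P}$, with vacuum $\Omega$. The fermion field $a$ acts on $\mathcal H$, and $a(f-{\rm P}f)\Omega=a^*({\rm P}f)\Omega=0$ for all $f$. The ideal gas has the Hamiltonian $\HH_0:=\dd\Gamma(|{\rm H}-\mu|)$ and the ground state $\Omega$. For a bounded Borel set $E\subset\R^2$ the operator $1_E{\rm P}1_E$ is trace class. Hence $\mathcal H\cong\mathcal F(E)\otimes\mathcal H'$, where $\mathcal F(E)$ is the usual fermionic Fock space over ${\rm L}^2(E)$, see \cite{BR}. So every unit vector in $\mathcal H$ has a reduced density operator on $\mathcal F(E)$.

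Let $v\in\mathsf C_0^\infty(\R^2)$ be real and radial. Choose $\zeta\in\mathsf C_0^\infty(\R^2;[0,1])$ equal to $1$ near the origin. We switch the interaction on in a large area by considering the quadratic form
\be\label{HR}
\HH_0+\frac\lambda2\iint\dd q\,\dd q'\,\zeta(q/R)\zeta(q'/R)\,v(q-q')\,a^*(q)a^*(q')a(q')a(q)\,.
\ee

\begin{prop}[\bf The infinite-area ground state]\label{limit}
There is $\lambda_0>0$, depending only on $B$, $\mu$, and $v$, such that for real $|\lambda|\le\lambda_0$ and all large $R$ the form \eqref{HR} defines a self-adjoint operator with a non-degenerate ground state. For every bounded Borel set $E$ its reduced density operator converges in trace norm, as $R\to\infty$, to a limit $\rho_E$ independent of $\zeta$. The \emph{local ground-state entropy}
\[
S_\lambda(E):=-\tr\rho_E\ln\rho_E
\]
is finite and invariant under translations and rotations of $E$.
\end{prop}

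By a \emph{bounded $\mathsf C^\infty$-region} we mean a bounded open set whose boundary consists of finitely many disjoint smooth Jordan curves, and which lies on one side of each of them. For the ideal gas $S_0(E)=\tr h_1(1_E{\rm P}1_E)$ with $h_1(t):=-t\ln t-(1-t)\ln(1-t)$. For such regions \cite[Theorem 8]{LSS} gives
\be\label{LSS}
S_0(L\L)=L\sqrt B\,|\p\L|\,\mathsf M_{\le\nu}(h_1)+o(L)\,,
\ee
with an explicit number $\mathsf M_{\le\nu}(h_1)>0$.

\begin{thm}[\bf Asymptotics of the local entropy of the interacting gas]\label{main}
If $\lambda_0>0$ is small enough, then there is a function $\sigma:[-\lambda_0,\lambda_0]\to(0,\infty)$ such that every bounded $\mathsf C^\infty$-region $\L$ obeys
\be\label{maineq}
S_\lambda(L\L)=\sigma(\lambda)\,L\,|\p\L|+\OO(L^{-1/30})\,,
\ee
as $L\to\infty$, uniformly in $|\lambda|\le\lambda_0$. Moreover, $\sigma(0)=\sqrt B\,\mathsf M_{\le\nu}(h_1)$ and
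\be\label{modulus}
|\sigma(\lambda)-\sigma(\lambda')|\le C\,|\lambda-\lambda'|\,\big(\ln|\lambda-\lambda'|\big)^6\,,\quad\lambda\ne\lambda'\,.
\ee
\end{thm}

\begin{remarks}
\begin{enumerate}
\item[(i)] The threshold $\lambda_0$ does not depend on $\L$ or $L$. The region may be disconnected and may have holes.
\item[(ii)] Formula \eqref{maineq} concerns the entropy of a single region. So it excludes every constant term, including spurious and shape-dependent ones which might cancel in the usual combinations of several entropies.
\end{enumerate}
\end{remarks}

Proposition \ref{limit} is proved in Subsection \ref{sub:local} and Theorem \ref{main} in Subsection \ref{sub:proof}. By scaling we assume $B=1$ from now on. The letters $C,c$ denote positive constants which may change from line to line, and $D(q,r)$ is the open disk with center $q$ and radius $r$.

\section{Underlying results for the interacting ground state}\label{sec:gs}

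\subsection{Definitions and results}

Points $x\in\Z^2$ are called \emph{sites}, and $|x|:=|x_1|+|x_2|$. Fix a real $\chi\in\mathsf C_0^\infty((-1,1)^2)$ with $\sum_x\chi(q-x)^2=1$, and $r_0$ with ${\rm supp}\,v\subset D(0,r_0)$.

A \emph{perturbation} is a family $W=(W_x)_{x\in\Z^2}$ of pairs $W_x=(m_x,u_x)$ of $\mathsf C^8$-functions. Here $m_x(q)$ is a symmetric $2\times2$ matrix and $u_x(q,q')$ is a scalar. Both vanish unless $q\in x+[-1,1]^2$, and $u_x$ vanishes unless $\|q-q'\|\le2r_0$. We write $\|W_x\|$ for the $\mathsf C^8$-norm, $\|W\|_\infty:=\sup_x\|W_x\|$, and $\|W\|_1:=\sum_x\|W_x\|$. A pair $(m,u)$ of globally defined functions is identified with the family $W_x=\chi(q-x)^2(m,u)$. The physical interaction is $W^\lambda:=(0,\lambda v(q-q'))$. To \emph{switch off} a site $x$ means to replace $W_x$ by $0$.

For finitely supported $W$ let $\HH(W):=\HH_0+\sum_x\WW_x$, where
\[
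\WW_x:=\int\dd q\,(\Pi a)^*(q)\cdot m_x(q)\,(\Pi a)(q)+\frac12\iint\dd q\,\dd q'\,u_x(q,q')\,a^*(q)a^*(q')a(q')a(q)\,.
\]
To give a meaning to this sum, let $\mathbb K_x$ be the second quantization of the form $\int(|\Pi f|^2+|f|^2)$ over $D(x,2r_0+2)$. The $k$th eigenvalue of this Neumann form is at least $ck$. By the Pauli principle $\mathbb K_x$ therefore dominates, up to a constant factor, the squared particle number in that disk. Hence $\pm\WW_x\le C\|W_x\|\mathbb K_x$ for real $W_x$. Splitting $a$ into its particle and hole parts gives $\sum_{x\in F}\mathbb K_x\le C(\HH_0+|F|)$ for finite $F\subset\Z^2$. By the KLMN theorem, $\HH(W)$ is self-adjoint with the form domain of $\HH_0$ if $W$ is real and $\|W\|_\infty$ is small.

Next we discretize the one-particle space. The functions
\[
g_{x,p}(q):=\tfrac12\exp\big(\ii\mathbf A(x)\cdot q+\ii p\cdot(q-x)\big)\chi(q-x)\,,\quad x\in\Z^2,\ p\in\pi\Z^2\,,
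\]
are magnetic translates of the $g_{0,p}$. By Parseval's identity $\sum|g_{x,p}\rangle\langle g_{x,p}|=1$, as in \cite{DGM}. For an integer $n>\nu$ put ${\rm P}_\infty:=\sum_{j>n}{\rm P}_j$. A \emph{label} is a triple $z=(x_z,p_z,j_z)$ with $j_z\in\{0,\dots,n,\infty\}$, and $\varphi_z:={\rm P}_{j_z}g_{x_z,p_z}$. Then $\|\varphi_z\|\le1$ and $\sum_z|\varphi_z\rangle\langle\varphi_z|=1$. Let $\langle p\rangle:=(1+\|p\|^2)^{1/2}$. Integration by parts and the Gaussian decay of the kernels give, for every $N$,
\be\label{decay}
|\langle g_{x,p}|\varphi_z\rangle|\le C_N\,\e^{-N|x-x_z|}\langle p-p_z\rangle^{-N}\,,\qquad
\|1_{\R^2\setminus D(x_z,r)}\varphi_z\|\le C\e^{-r}\,.
\ee
If $j_z\le n$, the first bound holds with the additional factor $\langle p_z\rangle^{-N}$. The same bounds apply to $\langle\varphi_y|\varphi_z\rangle=\delta_{j_yj_z}\langle g_{x_y,p_y}|\varphi_z\rangle$. The next lemma says that $|{\rm H}-\mu|$ is diagonally dominant in this frame.

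\begin{lemma}\label{frame}
One can choose $n$, $\beta\in(0,1)$, numbers $\epsilon_z$ with $c\langle p_z\rangle^2\le\epsilon_z\le C\langle p_z\rangle^2$, and a function $\varrho\ge0$ on $\Z^2$ such that
\[
|{\rm H}-\mu|\varphi_y=\epsilon_y\varphi_y+\sum_{z:\,j_z=j_y}r_{zy}\varphi_z\,,\qquad
\sum_{z:\,x_z=x_y+d}|r_{zy}|\le\varrho(d)\epsilon_y\,,
\]
and $\sum_d\varrho(d)(2+|d|)\e^{\beta|d|}\le1/4$.
\end{lemma}

We call $z$ a \emph{particle} if $j_z>\nu$ and then put $c_z^*:=a^*(\varphi_z)$. Otherwise $z$ is a \emph{hole} and $c_z^*:=a(\varphi_z)$. For a finite set $M$ of labels let $c_M^*:=\prod_{z\in M}c_z^*$, in some fixed order, and $\epsilon(M):=\sum_{z\in M}\epsilon_z$.

Because the $\varphi_z$ are not linearly independent, we calculate with independent Grassmann variables $\theta_z$ and their derivatives $\p_z$. For $k=0,1$ let $\mathcal G_k$ be the Banach algebra of series $Y=\sum_MY_M\theta_M$ with the norm
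\[
|Y|_k:=\sum_M|Y_M|\,(1+\epsilon(M))^k\,.
\]
We write $\widehat Y:=\sum_MY_Mc_M^*$. Then $\|\widehat Y\|\le|Y|_0$, and the vectors $\widehat Y\Omega$ are dense in $\mathcal H$. An operator $O^\sharp$ on series is a \emph{lift} of an operator $O$ on $\mathcal H$ if $O\widehat Y\Omega=\widehat{O^\sharp Y}\Omega$. By Lemma \ref{frame}, $\HH_0$ has the lift $\mathcal E+\mathcal R$, where $\mathcal E\theta_M:=\epsilon(M)\theta_M$ and $\mathcal R:=\sum r_{zy}\theta_z\p_y$, with $r_{zy}$ complex conjugated for holes.

\begin{lemma}\label{lift}
The operator $\WW_x$ has a lift $\WW_x^\sharp$, linear in $W_x$, which is a sum of a bounded number of operators
\[
\sum_{\mathbf z,\mathbf y}\Xi(\mathbf z,\mathbf y)\,\theta_{z_1}\cdots\theta_{z_k}\p_{y_1}\cdots\p_{y_r}\,,\quad k+r\in\{0,2,4\}\,.
\]
With $\mathfrak d:=\sum_i|x_{z_i}-x|+\sum_i|x_{y_i}-x|$ their coefficients satisfy
\be\label{Xi}
\sum_{\mathbf z}|\Xi(\mathbf z,\mathbf y)|\,\e^{3\mathfrak d}\le C\|W_x\|\times
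\begin{cases}\epsilon_{y_1}&\text{if }r=1\,,\\ \prod_{i\ge3}\epsilon_{y_i}^{-2}&\text{if }r\ne1\,.\end{cases}
\ee
\end{lemma}

Both lemmata are proved in Appendix \ref{app:frame}. All that we need to know about the ground state is contained in

\begin{prop}\label{gs}
There is $\delta\in(0,1)$ with the following properties. For every real, finitely supported $W$ with $\|W\|_\infty\le2\delta$, the operator $\HH(W)$ has a non-degenerate normalized ground state $\Psi(W)$, which is even. Let $W,W',V$ be real and finitely supported, with $\|W\|_\infty,\|W'\|_\infty,\|V\|_1\le\delta$. Then, for a suitable choice of phases:
\begin{enumerate}
\item[(a)] For every site $x$ and every even $Y\in\mathcal G_1$ we have
$\sum_p\langle p\rangle\|a(g_{x,p})\widehat Y\Psi(W)\|\le C|Y|_1$.
\item[(b)] $\Psi(W\pm V)=(1\pm\widehat Y+\widehat Y_\pm)\Psi(W)$, where $Y,Y_\pm$ are even, $|Y|_1\le C\|V\|_1$, and $|Y_\pm|_1\le C\|V\|_1^2$.
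\item[(c)] Suppose that $W$ and $W'$ differ only at the site $x$, and that the bounded operator $O$ commutes with $a(f)$ and $a^*(f)$ for all $f\in{\rm L}^2(D(x,r))$. Then the expectations of $O$ in $\Psi(W)$ and $\Psi(W')$ differ by at most $C\e^{-\beta r}\|O\|$.
\end{enumerate}
The constants do not depend on the supports.
\end{prop}

\subsection{Proof of Proposition \ref{gs}}

\underline{Step 1: the exponential ansatz.} Let $\HH^\sharp:=\mathcal E+\mathcal R+\sum_x\WW_x^\sharp$. We look for an even $T$ such that $\e^T$ is an eigenvector of $\HH^\sharp$. Since $\mathcal E+\mathcal R$ is a derivation, this means
\be\label{KT}
\mathcal ET=-\mathcal RT-\sum_x\e^{-T}\WW_x^\sharp\e^T\quad\text{modulo constants}\,.
\ee
We write $T=\sum t_{M,X}\theta_M$. Here $M\ne\emptyset$ has even cardinality, and the auxiliary index $X\subset\Z^2$ is a finite connected set containing the sites of $M$. Choose $\alpha\ge1$ with $\e^\alpha\ge1+\sup_y\sum_z|\langle\varphi_y|\varphi_z\rangle|$ and put
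\[
\|t\|:=\sup_{x_0}\sum_{X\ni x_0}\sum_M|t_{M,X}|\,\epsilon(M)\,\e^{\alpha|M|+\beta|X|}\,.
\]
We now assign an index $X$ to every term on the right-hand side of \eqref{KT}, which turns it into a fixed-point equation for $t$. For this purpose we fix shortest lattice paths between all pairs of sites in a translation-invariant way.

A term of $\mathcal RT$ replaces some $y\in M$ by $z$. We add the path from $x_y$ to $x_z$ to its index. A given site $x_0$ of the new index lies either in the old index or among the $|x_z-x_y|+1$ sites of the path. So by Lemma \ref{frame} the map $\mathcal E^{-1}\mathcal R$ has norm at most $1/4$.

A term of $\e^{-T}\WW_x^\sharp\e^T$ is specified by $(\mathbf z,\mathbf y)$, by a partition of the derivatives into at most four non-empty blocks, and by one monomial $(M_i,X_i)$ of $T$ for each block. Its index is the union of $\{x\}$, the sets $X_i$, and the paths from $x$ to all sites of $\mathbf z$ and $\mathbf y$. Define
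\[
n_x(M):=\sum_{y\in M}\e^{-|x_y-x|}\,,\qquad\epsilon_x(M):=\sum_{y\in M}\epsilon_y\,\e^{-|x_y-x|}\,.
\]
Any $k$ distinct labels at one site have total energy at least $ck^2$. Together with the Cauchy--Schwarz inequality this gives
\be\label{Pauli}
n_x(M)+n_x(M)^2\le C\epsilon_x(M)\,.
\ee
Also, $\sum_{y:\,x_y=x}\epsilon_y^{-2}\le C$. We now sum over $\mathbf z$ and $\mathbf y$, using one factor $\e^{\mathfrak d}$ in \eqref{Xi} for the weight of the paths and one to produce $n_x$ or $\epsilon_x$. By \eqref{Pauli} the sum of the absolute values of the coefficients, weighted with $\e^{\alpha|M|+\beta|X|}$, is at most
\be\label{multi}
C\|W_x\|\prod_i|t_{M_i,X_i}|\,\epsilon_x(M_i)\,\e^{\alpha|M_i|+\beta|X_i|}\,.
\ee
If we keep only the terms for which $x_0$ equals $x$ or lies on one of the paths, the third factor $\e^{\mathfrak d}$ improves \eqref{multi} by $\e^{-|x-x_0|}$. This controls the sum over $x$. If instead $x_0\in X_i$, we use $\sum_x\epsilon_x(M_i)\le C\epsilon(M_i)$. Every other factor in \eqref{multi} sums to at most $C\|t\|$, uniformly in $x$.

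Hence \eqref{KT} reads $t=-\mathcal E^{-1}\mathcal Rt+\mathcal P(t)$, where $\mathcal P$ is a polynomial of degree four whose multilinear parts have norms at most $C\|W\|_\infty$. For small $\delta$ and all complex $W$ with $\|W\|_\infty<4\delta$, the contraction principle yields a solution with $\|t\|\le C\|W\|_\infty$ which is holomorphic in $W$.

By induction over the iteration, $t_{M,X}$ depends only on the $W_x$ with $x\in X$, and it vanishes if these do. Therefore $T=T(W)\in\mathcal G_1$ for finitely supported $W$. For the same reason the derivative $\dot t$ in a direction $V_x$ supported at one site has only entries with $X\ni x$. Cauchy's estimate then gives
\be\label{dot}
\sum_{M,X}|\dot t_{M,X}|\,\epsilon(M)\,\e^{\beta|X|}\le C\|V_x\|\quad\text{if }\|W\|_\infty\le3\delta\,.
\ee

\underline{Step 2: the eigenvector is the ground state.} Let $W$ be real. By \eqref{Xi} and \eqref{Pauli}, $\HH^\sharp$ is bounded from $\mathcal G_1$ to $\mathcal G_0$. So $\widehat Y\Omega$ lies in the domain of $\HH(W)$ for $Y\in\mathcal G_1$, and
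\[
\Psi=\Psi(W):=\e^{\widehat T}\Omega\big/\|\e^{\widehat T}\Omega\|
\]
is an eigenvector, with eigenvalue $E_0$, say. The operator $\widetilde\HH:=\e^{-T}(\HH^\sharp-E_0)\e^T$ annihilates constants. Thus only terms in which a derivative falls on $\theta_M$ contribute to $\widetilde\HH\theta_M$. The estimates of Step 1 give
\[
|(\widetilde\HH-\mathcal E)\theta_M|_0\le\big(\tfrac14+C\|W\|_\infty\big)\epsilon(M)\le\tfrac12\epsilon(M)\,.
\]
If ${\rm Re}\,\xi<\Delta:=\frac14\inf_z\epsilon_z$, then $|\epsilon(M)-\xi|\ge\frac34\epsilon(M)$ for $M\neq\emptyset$. For any $Y\in\mathcal G_0$ a Neumann series therefore yields a holomorphic $Y(\xi)\in\mathcal G_1$ with $(\widetilde\HH-\xi)Y(\xi)=Y$ modulo constants. So the resolvent of $\HH(W)-E_0$ on $\Psi^\perp$, applied to a dense set of vectors, extends holomorphically to ${\rm Re}\,\xi<\Delta$. By Stone's formula, $\HH(W)-E_0\ge\Delta$ on $\Psi^\perp$.

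\underline{Step 3: claims (a) and (b).} Split $a(g_{x,p})=a({\rm P}g_{x,p})+a'_p$. The first summand has norm $\OO(\langle p\rangle^{-N})$. The second annihilates $\Omega$, so that
\[
a_p'\widehat Y\Psi=[a'_p,\widehat Y]\Psi+\widehat Y[a'_p,\widehat T]\Psi\,.
\]
By \eqref{decay} we have $\sum_p\langle p\rangle\|[a'_p,c_M^*]\|\le C\epsilon_x(M)$ for even $|M|$. This proves (a).

By \eqref{dot} the function $\xi\mapsto\exp(T(W+\xi V)-T(W))\in\mathcal G_1$ and its reciprocal are holomorphic and bounded by a constant for $|\xi|\le2\delta/\|V\|_1$. Hence their $k$th derivatives on $[-1,1]$ are $\OO(\|V\|_1^k)$. The same then holds for the normalizing factor, and Taylor's formula gives (b).

\underline{Step 4: claim (c).} Let $\omega:=\langle\Psi|\cdot\Psi\rangle$, and assume at first $\|O\|\le1$ and $\omega(O)=0$. We have $c_z\Psi=B_z\Psi$, where $B_z:=[c_z,\widehat T]=\sum_Mb_{z,M}c_M^*$. With $d(z,M):=\max_{y\in M}|x_y-x_z|$, \eqref{decay} implies
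\be\label{Bz}
\sum_M|b_{z,M}|\,\e^{\alpha|M|+\beta d(z,M)}\le C\|t\|\,,\qquad
\|[O,c_y]\|+\|[O,c_y^*]\|\le C\e^{-\beta(r-|x_y-x|)}\,.
\ee
Let $\mathsf f(\tau)\le1$ be the supremum of $|\omega(Oc_{M'}^*c_{M''})|$ over all normal-ordered monomials whose labels satisfy $|x_z-x|\le\tau$. The empty monomial contributes zero. If $M''\ne\emptyset$, we replace the rightmost $c_z$ by $B_z$. If $M''=\emptyset\ne M'$, we move the leftmost $c_z^*$ through $O$, replace it by $B_z^*$, and move this back. By \eqref{Bz} the two moves cost at most $C\e^{-\beta(r-\tau)}$.

In both cases we restore the normal order. The labels within $M'$ and within $M''$ are distinct. So each of the $|M|$ new operators multiplies the sum of the absolute values of the coefficients by at most $\e^\alpha$. This shows
\[
\mathsf f(\tau)\le C\e^{-\beta(r-\tau)}+\sup_z\sum_M|b_{z,M}|\,\e^{\alpha|M|}\,\mathsf f\big(\tau+d(z,M)\big)\,.
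\]
The finite number $\mathsf f^*:=\sup_{\tau\ge0}\e^{\beta(r-\tau)}\mathsf f(\tau)$ thus obeys $\mathsf f^*\le C+C\|t\|\mathsf f^*$. For small $\delta$ we get $\mathsf f^*\le C$.

For general $O$, the derivative of $\omega(O)$ along the segment from $W$ to $W'$ equals
\[
\sum_{M,X}\Big[\dot t_{M,X}\,\omega\big((O-\omega(O))c_M^*\big)+\overline{\dot t_{M,X}}\,\omega\big(c_M(O-\omega(O))\big)\Big]\,.
\]
Here $X\ni x$, so each expectation is bounded by $C\e^{-\beta(r-|X|)}\|O\|$. Now \eqref{dot} gives (c). \qed

\section{From the ground state to its local entropies}

\subsection{A second-order continuity estimate}

For a positive trace-class operator let $S(\rho):=-\tr\rho\ln(\rho/\tr\rho)$. On a tensor product $\mathcal H_1\otimes\mathcal H_2\otimes\mathcal H_3$ we consider the conditional entropy $F(\rho):=S(\rho_{12})-S(\rho_2)$. For vectors we put $F(\psi):=F(|\psi\rangle\langle\psi|)$, which is homogeneous of degree two.

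\begin{lemma}\label{AFW}
Let $K\ge1$ act on $\mathcal H_1$, with $\tr\e^{-K}\le1$, and let $\|\psi\|_K:=\|K^{1/2}\psi\|$. Assume $\|\psi\|_K\le A$ and $\|\eta\|_K\le\varepsilon A$ with $\varepsilon\le1$, and that all vectors in the span of $\psi,\eta$ have finite marginal entropies. Then $|F(\psi)|\le A^2$ and
\[
|F(\psi+\eta)-F(\psi)|\le CA^2\varepsilon^{3/4}\,,\qquad
|F(\psi+\eta)+F(\psi-\eta)-2F(\psi)|\le CA^2\varepsilon^{3/2}\,,
\]
with a universal constant $C$.
\end{lemma}

\begin{proof}
The Araki--Lieb inequality, subadditivity, and the Gibbs variational principle give $|F(\psi)|\le S(\rho_1)\le\|\psi\|_K^2$. We may assume $A=1$.

Let $\rho=|\psi_1\rangle\langle\psi_1|+|\psi_2\rangle\langle\psi_2|$. For any subsystem, the entropy of the marginal of $\rho$ minus the entropies of the marginals of $\psi_1$ and $\psi_2$ is a Holevo quantity. By the monotonicity of the relative entropy it lies in $[0,S(\rho)]$. Hence $|F(\rho)-F(\psi_1)-F(\psi_2)|\le S(\rho)$.

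Now take $\rho=|\psi\rangle\langle\psi|+|\phi\rangle\langle\phi|$, where $\phi$ is a multiple of $\eta$ with $\|\phi\|_K\le\tau\le1$. Then $S(\rho)\le\tau^2(1+\ln(1+\tau^{-2}))\le C\tau^{3/2}$. A rotation of the pair $(\psi,\phi)$ by an angle $\vartheta$ does not change $\rho$. Therefore
\[
F(\psi\cos\vartheta+\phi\sin\vartheta)+F(\phi\cos\vartheta-\psi\sin\vartheta)=F(\psi)+\OO(\tau^{3/2})\,.
\]
The choice $\phi=\eta$, $\vartheta=\pi/4$ gives the second estimate. The choice $\phi=\varepsilon^{-1/2}\eta$, $\tan\vartheta=\tau=\varepsilon^{1/2}$ gives the first, because the second summand on the left is then $\OO(\varepsilon)$.
\end{proof}

\subsection{Local entropies and the proof of Proposition \ref{limit}}\label{sub:local}

For a bounded Borel set $E$ let $\#E$ be the number of sites $x$ for which $x+[-1,1]^2$ meets $E$. Let $S_W(E)$ be the entropy of $\Psi(W)$ reduced to $E$.

We first construct an operator $K$ for Lemma \ref{AFW}. Define ${\rm J}:\ell^2\to{\rm L}^2(E)$ by ${\rm J}e_{x,p}:=\langle p\rangle^{-1}1_Eg_{x,p}$, where $x$ runs through these $\#E$ sites, and let ${\rm k}_E:=({\rm JJ}^*)^{-1}$. By the frame identity ${\rm J}$ has dense range, and
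\[
\langle1_Ef|{\rm k}_E1_Ef\rangle\le\sum_{x,p}\langle p\rangle^2|\langle g_{x,p}|f\rangle|^2\,,\qquad
\tr\e^{-\tau{\rm k}_E}\le\sum_{x,p}\e^{-\tau\langle p\rangle^2}\le C\,\#E/\tau\,.
\]
By the second bound, $\dd\Gamma({\rm k}_E)$ has at most $\exp(C\sqrt{s\,\#E})$ eigenvalues in $[0,s]$. So for a large constant $C_0$ the operator
\[
K_E:=C_0\,(\#E)^{1/2}\big(\#E+\dd\Gamma({\rm k}_E)\big)^{1/2}
\]
on $\mathcal F(E)$ satisfies $\tr\e^{-K_E}\le1$. The first bound and Proposition \ref{gs}(a) give, for even $Y$,
\be\label{Kbound}
\|K_E\widehat Y\Psi(W)\|\le C\,\#E\,|Y|_1\,,\quad\text{and in particular}\quad S_W(E)\le C\,\#E\,.
\ee

Let $\rho,\rho'$ be density operators on $\mathcal F(E)$ in which $K_E^2$ has expectation at most $C(\#E)^2$. Suppose that their decreasingly ordered eigenvalues $(\pi_k)$, $(\pi_k')$ have $\ell^1$-distance $\tau$. Then
\be\label{spectral}
|S(\rho)-S(\rho')|\le C\,\#E\;\tau^{3/16}\,.
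\ee
Indeed, let $(e_k)$ be an eigenbasis of $K_E$ with increasing eigenvalues, let $\psi:=\sum\sqrt{\pi_k}\,e_k\otimes e_k$, and define $\psi'$ likewise. Rearrangement gives $\|K_E\psi\|,\|K_E\psi'\|\le C\#E$. Since $\|\psi-\psi'\|^2\le\tau$, we get $\|\psi-\psi'\|_{K_E}^2\le C\#E\,\tau^{1/2}$. Now apply Lemma \ref{AFW} with trivial $\mathcal H_2$.

Suppose next that $W$ and $W'$ differ only at the site $x$. The disk around $x$ of radius $\dist(x,\p E)$ lies in $E$ or in its complement. By Proposition \ref{gs}(c) the states reduced to the other tensor factor are close in trace norm; it suffices to test these even states with even operators. The two marginals of a vector have the same non-zero spectrum. So \eqref{spectral} yields
\be\label{local}
|S_{W'}(E)-S_W(E)|\le C\,\#E\;\e^{-c\,\dist(x,\p E)}\,.
\ee

We call a real perturbation $W$, not necessarily finitely supported, \emph{admissible} if $\|W\|_\infty\le\delta/4$. Take finitely supported admissible perturbations which agree with $W$ on larger and larger disks. By Proposition \ref{gs}(c) their ground states reduced to $E$ converge in trace norm, and the limit depends only on $W$. By \eqref{spectral} the entropies converge to the entropy $S_W(E)$ of the limit. The bounds $S_W(E)\le C\#E$ and \eqref{local} persist.

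Choose $\lambda_0$ so small that, for $|\lambda|\le\lambda_0$ and large $R$, both $W^\lambda$ and its cut-off version in \eqref{HR} have norm at most $\delta/8$. Then $S_\lambda=S_{W^\lambda}$. Magnetic translations and rotations commute with ${\rm H}$ and only move the cutoff. This proves Proposition \ref{limit}. \qed

\medskip

If the complement $E^{\rm c}$ is bounded, we put $S_W(E):=S_W(E^{\rm c})$. Null sets are ignored, and juxtaposition of disjoint sets denotes their union. We write
\[
S(\sA|\sB):=S(\sA\sB)-S(\sB)\,,\qquad I(\sA:\sC|\sB):=S(\sA|\sB)-S(\sA|\sB\sC)\,,
\]
and $I(\sA:\sC)$ if $\sB=\emptyset$. Subscripts $W$, $\lambda$, or $0$ indicate the state. With $\sD:=(\sA\sB\sC)^{\rm c}$ we have
\be\label{SSA}
I(\sA:\sC|\sB)=I(\sA:\sC|\sD)=S(\sA|\sB)+S(\sA|\sD)\ge0\,.
\ee
The inequality is strong subadditivity or weak monotonicity \cite{LR}, depending on which of the four sets is unbounded. Both carry over to even fermionic states by a Jordan--Wigner transformation, see also \cite{AM}. In particular, $|S(\sA|\sB)|\le S(\sA)$. By the chain rule, if $\sA'\supset\sA$ and $\sC'\supset\sC$ are disjoint, then
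\be\label{mono}
I(\sA:\sC|\sB)\le I\big(\sA':\sC'\,\big|\,\sB\setminus\sA'\sC'\big)\,.
\ee
Finally, the entropy of a disk depends continuously on its radius. For the mean particle number in a thin annulus tends to zero with its width, and so does its entropy, by \eqref{spectral} with the vacuum as $\rho'$.

\subsection{Dependence of the entropy on the perturbation}

From now on $L$ is large and
\[
w:=(\ln L)^2\,.
\]
Every set, or else its complement, is contained in a disk of radius $CL$. The symbol $\approx$ means equality up to an error $\OO(L^{-\infty})$, that is, $\OO(L^{-N})$ for every $N$. We write $\Ot(\cdot)$ for $\OO(w^C\,\cdot)$ and put
\[
\|V\|_E:=\sum_{x:\ \dist(x,\p E)\le w}\|V_x\|\,.
\]

\begin{prop}\label{response}
\begin{enumerate}
\item[(a)] If $W$ and $W+V$ are admissible, then
\[
|S_{W+V}(E)-S_W(E)|\le Cw^2\|V\|_E+\OO(L^{-\infty})\,.
\]
\item[(b)] If also $W-V$ is admissible and $\|V\|_E\le\delta/4$, then
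\[
|S_{W+V}(E)+S_{W-V}(E)-2S_W(E)|\le Cw^2\|V\|_E^{3/2}+\OO(L^{-\infty})\,.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $E$ is bounded. By \eqref{local} we may also assume that $W$ is finitely supported and that $\|V\|_E=\|V\|_1$. For a site $x$ let
\[
f_x(U):=S_U(E)-S_U\big(E\setminus D(x,w)\big)\,.
\]
This is a conditional entropy $F(\Psi(U))$ with $\mathcal H_1=\mathcal F(E\cap D(x,w))$. By \eqref{Kbound} and Proposition \ref{gs}(b), Lemma \ref{AFW} applies with $A^2=Cw^2$. We use its first estimate to remove $\widehat Y_\pm$ and its second one for $\pm\widehat Y$. For $\|U\|_\infty,\|U'\|_1\le\delta$ this gives
\be\label{second}
|f_x(U)|\le Cw^2\,,\qquad|f_x(U+U')+f_x(U-U')-2f_x(U)|\le Cw^2\|U'\|_1^{3/2}\,.
\ee

We pass from $W$ to $W\pm V$ one site at a time. Let $U$ be the perturbation reached just before the site $x$ is changed. By \eqref{local} for the set $E\setminus D(x,w)$, this step changes $S(E)$ by $f_x(U\pm V_x)-f_x(U)+\OO(L^{-\infty})$. Given $\varepsilon$ with $0<\|V_x\|\le\varepsilon\le\delta/2$, choose $k\ge0$ such that $V_x':=2^kV_x$ has its norm in $(\varepsilon/2,\varepsilon]$. Doubling the step $k$ times and summing the errors from \eqref{second} yields
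\be\label{dyadic}
f_x(U\pm V_x)-f_x(U)=2^{-k}\big[f_x(U\pm V_x')-f_x(U)+\OO(w^2\varepsilon^{3/2})\big]\,,\qquad 2^{-k}\le2\|V_x\|/\varepsilon\,.
\ee
For (a) take $\varepsilon=\delta/2$. Then the bracket is $\OO(w^2)$.

For (b) take $\varepsilon=\|V\|_1$, so that $\|U-W\|_1\le\varepsilon$. The points $W$, $U$, $U\pm V_x'$, $W\pm V_x'$ form a parallelogram. Applying \eqref{second} to its two diagonals shows that $U$ may be replaced by $W$ in the bracket. After that, the brackets for the two signs add up to $\OO(w^2\varepsilon^{3/2})$, again by \eqref{second}. The factors $2^{-k}$ sum over $x$ to at most $2$.
\end{proof}

In particular, sites farther than $w$ from $\p E$ may be switched off at a cost $\OO(L^{-\infty})$. We will use this repeatedly.

\subsection{Estimates for mutual informations}

We begin with the ideal gas.

\begin{lemma}\label{free}
Let $\sA,\sB,\sC$ be disjoint, $\sA$ bounded, and $d:=\dist(\sA,\sC)\ge w$. Then $I_0(\sA:\sC)\approx0$ and
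\[
I_0(\sA:\sC|\sB)\le Cd^{-3/2}\,\#(\p\sA\cup\p\sB\cup\p\sC)+\OO(L^{-\infty})\,.
\]
\end{lemma}

\begin{proof}
Let ${\rm C}_E:=\ii[1_E,{\rm P}]$ and $\tilde h(s):=h_1(\frac12-(\frac14-s^2)^{1/2})$ for $|s|\le\frac12$. Then $S_0(E)=\frac12\tr\tilde h({\rm C}_E)$. The function $\tilde h$ is even, and its derivative is H\"older continuous with exponent $3/4$.

According to \cite[Lemma 12]{LSS}, $1_{D(0,r)}{\rm P}_j$ lies in every Schatten--von Neumann class $\mathfrak S_p$, $p>0$, and $\|1_{D(0,r)}{\rm P}_j1_{D(0,R)^{\rm c}}\|_p\le C\exp(-(R-r)^2/8)$ for $R>r$. So any two unit squares satisfy
\be\label{squares}
\|1_\square{\rm P}1_{\square'}\|_p\le C_p\,\e^{-c\,\dist(\square,\square')^2}\,.
\ee
A pair of squares contributes to ${\rm C}_E$ only if its convex hull meets $\p E$. For $p\le1$ the $p$-triangle inequality therefore gives $\|{\rm C}_E\|_p^p\le C_p\,\#\p E$.

Let $\sX$ be the $w/2$-neighborhood of $\sA$. By \eqref{squares}, up to errors $\OO(L^{-\infty})$ in trace norm, ${\rm C}_\sA$ equals its compression to ${\rm L}^2(\sX)$ and ${\rm C}_\sC$ equals its compression to ${\rm L}^2(\sX^{\rm c})$. Then ${\rm C}_{\sA\sC}={\rm C}_\sA+{\rm C}_\sC$ is their direct sum, up to the same errors. The $\ell^1$-distance of two sequences of singular values is bounded by the trace-norm distance, and $\tilde h$ is Lipschitz. This proves the first claim.

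By Jackson's theorem there is an even polynomial $\pi_k$ of degree at most $k$ with $\pi_k(0)=0$ and $|\tilde h-\pi_k|\le Ck^{-7/4}$. Its coefficients are bounded by $C^k$, and $|\pi_k'|\le Ck^2$ by Markov's inequality. Hence
\[
|\tilde h(s)-\pi_k(s)|\le C\min\{k^{-7/4},k^2|s|\}\le Ck^{-3/2}|s|^{1/15}\,,
\]
and replacing $\tilde h$ by $\pi_k$ changes $S_0(E)$ by at most $Ck^{-3/2}\#\p E$. For even $j\ge2$, with $q_{j+1}:=q_1$,
\[
\tr{\rm C}_E^{\,j}=\ii^j\int\dd q_1\cdots\dd q_j\prod_{i=1}^j\big(1_E(q_i)-1_E(q_{i+1})\big){\rm P}(q_i,q_{i+1})\,.
\]
In the signed sum over $E=\sA\sB,\sB\sC,\sB,\sA\sB\sC$ the integrand vanishes unless one point lies in $\sA$ and another in $\sC$. So this sum is bounded by $C^j|\sA|\e^{-d}$. For $k=\lfloor cd\rfloor$ with small $c$, the polynomial contributes at most $C|\sA|\e^{-d/2}\approx0$.
\end{proof}

The first claim carries over to the interacting gas.

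\begin{lemma}\label{A0}
If $W$ is admissible, $\sA$ is bounded, and $\dist(\sA,\sC)\ge10w$, then $I_W(\sA:\sC)\approx0$.
\end{lemma}

\begin{proof}
Let $d(q):=\dist(q,\sA)$, $\sA':=\{d\le4w\}$, and $\sC':=\{d\ge6w\}$. Let $W'$ arise from $W$ by switching off the sites with $2w\le d\le8w$. By Proposition \ref{response}(a), \eqref{mono}, and Lemma \ref{free},
\[
I_W(\sA:\sC)\approx I_{W'}(\sA:\sC)\le I_{W'}(\sA':\sC')\approx I_0(\sA':\sC')\approx0\,.\qedhere
\]
\end{proof}

\section{From straight to curved boundaries}

\subsection{Bending as a perturbation}

For a smooth real function $\kappa$ let $\gamma$ be the curve, parametrized by arc length, with curvature $\kappa$, $\gamma(0)=0$, and $\gamma'(0)=(1,0)$. Let $\mathbf n$ be its unit normal, with $\gamma''=\kappa\mathbf n$ and $\mathbf n(0)=(0,1)$. We use the area-preserving coordinates
\be\label{chart}
\Phi_\kappa(s,t):=\gamma(s)+\frac{2t}{1+\sqrt{1-2\kappa(s)t}}\,\mathbf n(s)\,.
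\ee

\begin{lemma}\label{bend}
Let $R\ge w^2$, and let $\varepsilon:=R\|\kappa\|_\infty+R^2\|\kappa'\|_{\mathsf C^{10}}$, with the norms taken on $[-4R,4R]$, be sufficiently small. Then the restriction of $\Phi_\kappa$ to $[-2R,2R]^2$ extends to a diffeomorphism $\Phi$ of $\R^2$, and there is a real perturbation $V^\kappa$ with $\|V^\kappa\|_\infty\le C\varepsilon$ such that, for all $E$,
\be\label{pull}
S_\lambda(\Phi(E))=S_{W^\lambda+V^\kappa}(E)\,.
\ee
Let $x=(s,t)$ be a site with $|s|\le3R/2$ and $|t|\le200w$, and let $\varkappa_x$ be the $\mathsf C^{10}$-norm of $\kappa$ on $[s-2r_0-1,s+2r_0+1]$. Then there is a linear map $\mathcal L_x$, independent of $\kappa$, with
\be\label{linear}
\|\mathcal L_x\kappa\|=\Ot(\varkappa_x)\,,\qquad\|V_x^\kappa-\mathcal L_x\kappa\|=\Ot(\varkappa_x^2)\,.
\ee
\end{lemma}

The proof is given in Appendix \ref{app:bend}. We will cut the boundary into arcs of a length $\ell$ with
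\be\label{scales}
cL^{12/13}\le\ell\le CL^{12/13}\,,\quad\text{and we put}\quad b:=\ell^{3/4}\,,\quad N:=\lfloor\ell^{1/8}\rfloor\,.
\ee
The curvature of a fixed smooth curve, scaled by $L$, satisfies
\be\label{slow}
\|\kappa\|_\infty\le C/L\,,\qquad\|\kappa'\|_{\mathsf C^{10}}\le C/L^2\,.
\ee
For such $\kappa$ we use Lemma \ref{bend} with $R=\ell$, so that $\varepsilon=\OO(\ell/L)$.

The next lemma shows that curvature has no first-order effect. For $\ell'\in\{\ell,2\ell\}$ let $\sR^+$ and $\sR^-$ be the upper and lower halves of $[-\ell'/2,\ell'/2]\times[-100w,100w]$, and let
\[
\mathcal I(\kappa,\ell'):=I_\lambda\big(\Phi_\kappa(\sR^+):\Phi_\kappa(\sR^-)\big)\,.
\]

\begin{lemma}\label{arc}
If $\kappa$ satisfies \eqref{slow}, then $\mathcal I(\kappa,\ell')=\mathcal I(0,\ell')+\Ot\big((\ell/L)^{3/2}\big)$.
\end{lemma}

\begin{proof}
Let $\tilde\kappa(s):=-\kappa(-s)$. Then $\Phi_{\tilde\kappa}(s,t)=-\Phi_\kappa(-s,-t)$. Rotation invariance and the symmetry of the mutual information give $\mathcal I(\tilde\kappa,\ell')=\mathcal I(\kappa,\ell')$.

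Let $E$ be one of $\sR^+$, $\sR^-$, $\sR^+\sR^-$. There are $\Ot(\ell)$ sites within distance $w$ of $\p E$. On the relevant interval $\kappa+\tilde\kappa$ has $\mathsf C^{10}$-norm $\OO(\ell/L^2)$. So \eqref{linear} gives
\[
\|V^\kappa\|_E=\Ot(\ell/L)\,,\qquad\|V^\kappa+V^{\tilde\kappa}\|_E=\Ot(\ell^2/L^2)\,.
\]
By \eqref{pull} and the two parts of Proposition \ref{response},
\begin{align*}
S_\lambda(\Phi_\kappa(E))+S_\lambda(\Phi_{\tilde\kappa}(E))
&=S_{W^\lambda+V^\kappa}(E)+S_{W^\lambda-V^\kappa}(E)+\Ot(\ell^2/L^2)\\
&=2S_\lambda(E)+\Ot\big((\ell/L)^{3/2}\big)\,.
\end{align*}
It remains to combine the three choices of $E$.
\end{proof}

\subsection{An approximate Markov property along the boundary}

We first treat a straight cut. Consider the box and the window
\[
\sZ:=[-3b,3b]\times[-5w,5w]\,,\qquad\sQ:=[-20Nb,20Nb]\times[-40w,40w]\,.
\]
Let $\sQ^-$ and $\sQ^+$ be the parts of $\sQ\setminus\sZ$ below and above the horizontal axis.

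\begin{lemma}\label{A1}
We have $I_\lambda(\sZ:\sQ^{\rm c}|\sQ^-)=I_\lambda(\sZ:\sQ^{\rm c}|\sQ^+)=\Ot(1/N)$.
\end{lemma}

\begin{proof}
The equality is \eqref{SSA}. We first prove a bound of this kind for a cut with a step and then straighten the step.

Let $\mathsf s(k)$ be the entropy of a rectangle of length $10Nb$ and height $kw$. Apply Lemma \ref{A0} to $\sA=[0,10Nb]\times[0,10w]$ and to the complement $\sC$ of $[-10w,10Nb+10w]\times[-10w,20w]$. The frame between them consists of two copies of $\sA$ and two end pieces, whose entropies are $\OO(w^2)$ by \eqref{Kbound}. Hence
\[
\mathsf s(10)+\mathsf s(30)-Cw^2\le S_\lambda(\sA)+S_\lambda(\sC)\approx S_\lambda(\sA\sC)\le2\,\mathsf s(10)+Cw^2\,,
\]
so that $\mathsf s(30)-\mathsf s(10)\le Cw^2$.

Now divide $\sR:=[0,10Nb]\times[-20w,20w]$ into a bottom layer $\sB$ and a top layer $\sD$, both of height $10w$, and the middle layer $\sY$. Divide $\sY$, from left to right, into boxes $\sY_1,\dots,\sY_N$ of length $10b$. The chain rule and \eqref{SSA} give
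\[
\sum_{j=1}^NI_\lambda(\sY_j:\sR^{\rm c}|\sB\sY_1\cdots\sY_{j-1})=I_\lambda(\sY:\sR^{\rm c}|\sB)=2\big(\mathsf s(30)-\mathsf s(10)\big)\le Cw^2\,.
\]
So one summand is at most $Cw^2/N$. We translate the whole configuration so that this $\sY_j$ is centered at the origin.

Fix a smooth non-increasing function $\psi$ equal to $1$ on $(-\infty,-4]$, to $0$ on $[-3,3]$, and to $-1$ on $[4,\infty)$. Let $\kappa$ be the curvature of the graph of $10w\,\psi(\cdot/b)$. It is supported in an interval of length $\OO(b)$, and its $k$th derivative is $\OO(w/b^{2+k})$. Lemma \ref{bend} applies with $R=20Nb$, since $\varepsilon=\OO(N^2w/b)\to0$.

We have $\Phi(\sZ)=\sZ\subset\sY_j$ and $\Phi(\sQ)\supset\sR$. The part of $\sR\setminus\sY_j$ below the graph is $\sB\sY_1\cdots\sY_{j-1}$. Thus \eqref{mono} gives
\[
I_\lambda\big(\Phi(\sZ):\Phi(\sQ)^{\rm c}\,\big|\,\Phi(\sQ^-)\big)\le Cw^2/N\,.
\]
By \eqref{linear}, $\|V^\kappa\|_E=\Ot(1/b)$ whenever $\p E\subset\sQ$. So \eqref{pull} and Proposition \ref{response}(a) allow us to remove $\Phi$ at the cost $\Ot(1/b)$.
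\end{proof}

Next let $J$ be one of the intervals $[0,100w]$, $[-100w,0]$, $[-100w,100w]$. Let $\sA:=[-\ell/2,\ell/2]\times J$, and let $\sB$ consist of one or both of the adjacent rectangles $\sA\pm(\ell,0)$. With the maximum norm $|\cdot|_\infty$ on $\R^2$ let $\sC:=\{|q|_\infty>3\ell/2\}$.

\begin{lemma}\label{Markov}
If $\kappa$ satisfies \eqref{slow} and $W:=W^\lambda+V^\kappa$, then $I_W(\sA:\sC|\sB)=\Ot(\ell^{-1/8})$.
\end{lemma}

\begin{proof}
We want to switch off all sites in the ring $\{\ell-2b\le|q|_\infty\le\ell+2b\}$, which separates $\sA$ from $\sC$. The ring meets $\p\sB$ only along the two or four horizontal edges of $\sB$. We call a site of the ring \emph{critical} if its distance from $\p\sB$ is at most $w$. Let $W'$ arise from $W$ by switching off the critical sites.

Let $\sZ_i\subset\sQ_i$ be the translates of $\sZ\subset\sQ$ centered at the midpoints of the horizontal edges. For large $L$ the windows $\sQ_i$ are at least $20w$ apart and meet neither $\sA$ nor $\sC$. The set $\sB_i:=(\sB\cap\sQ_i)\setminus\sZ_i$ is a translate of $\sQ^+$ or $\sQ^-$. Put $\Delta_i:=I(\sZ_i:\sQ_i^{\rm c}|\sB_i)$. By Lemma \ref{A1}, \eqref{linear}, and Proposition \ref{response}(a), its value for $W$ is
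\[
\Delta_i=\Ot(1/N+Nb/L)=\Ot(\ell^{-1/8})\,.
\]
The same holds for $W'$, because all critical sites are farther than $w$ from $\p\sZ_i$, $\p\sQ_i$, and $\p\sB_i$.

For each of the sets $E=\sB,\sA\sB,\sB\sC,\sA\sB\sC$ we have the identity
\[
S(E)=S(E\setminus\sZ_i)+S(\sB\cap\sZ_i|\sB_i)-I(\sB\cap\sZ_i:E\setminus\sQ_i|\sB_i)\,.
\]
The second term on the right does not depend on $E$. The conditional mutual information lies in $[0,\Delta_i]$ by \eqref{mono}. Removing the boxes one after the other, we find for $\sB':=\sB\setminus\bigcup_i\sZ_i$, and for both $W$ and $W'$,
\[
|I(\sA:\sC|\sB)-I(\sA:\sC|\sB')|\le2\sum_i\Delta_i\,.
\]
The critical sites are also farther than $w$ from $\p\sB'$. Hence $I_W(\sA:\sC|\sB')\approx I_{W'}(\sA:\sC|\sB')$, and therefore
\[
I_W(\sA:\sC|\sB)=I_{W'}(\sA:\sC|\sB)+\Ot(\ell^{-1/8})\,.
\]

Let $W''$ arise from $W'$ by switching off the remaining sites of the ring. Put $\sA'':=\{|q|_\infty<\ell-b\}$, $\sC'':=\{|q|_\infty>\ell+b\}$, and $\sB'':=\sB\setminus\sA''\sC''$. The boundaries of these sets have distance at least $b$ from all sites outside the ring. So
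\[
I_{W'}(\sA:\sC|\sB)\approx I_{W''}(\sA:\sC|\sB)\le I_{W''}(\sA'':\sC''|\sB'')\approx I_0(\sA'':\sC''|\sB'')\,.
\]
By Lemma \ref{free} the last expression is $\OO(\ell\,b^{-3/2})=\OO(\ell^{-1/8})$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sub:proof}

We drop the subscript $\lambda$. All estimates are uniform in $|\lambda|\le\lambda_0$. For a Jordan curve $\Gamma$ let $S[\Gamma]$ be the entropy of its interior.

\underline{Step 1: reduction to collars.} Suppose that a bounded region $E$ is bounded by finitely many Jordan curves $\Gamma_i$ at mutual distances at least $10w$. Then
\be\label{add}
S(E)\approx\sum_iS[\Gamma_i]\,.
\ee
To see this, let $\sA$ be the interior of an innermost curve. Either the symmetric difference $E\triangle\sA$ or its complement has distance at least $10w$ from $\sA$. Call this set $\sC$. Then $\sA\sC$ is $E$ or $E^{\rm c}$, and \eqref{add} follows from Lemma \ref{A0} by induction.

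It therefore suffices to consider $S[\Gamma]$ for $\Gamma=L\Gamma_0$ with a fixed smooth Jordan curve $\Gamma_0$. Formula \eqref{chart}, with $\gamma$ now parametrizing $\Gamma$, defines coordinates $s\in\R/|\Gamma|\Z$, $|t|\le cL$ near $\Gamma$. Let $\sX^+:=\{0\le t\le100w\}$ and $\sX^-:=\{-100w\le t\le0\}$. Applying \eqref{add} to the three annuli $\sX^+$, $\sX^-$, and $\sX^+\sX^-$ gives
\be\label{collar}
2S[\Gamma]\approx I(\sX^+:\sX^-)\,.
\ee

\underline{Step 2: reduction to arcs.} Let $k$ be an integer of the order $L^{1/13}$, so that $\ell:=|\Gamma|/k$ satisfies \eqref{scales}. Let $\sX$ be one of the three annuli. Cut it into consecutive pieces $\sX_j$, $j\in\Z/k\Z$, of length $\ell$ in the coordinate $s$. After a rigid motion, $\sX_j$ is the image under $\Phi$ of the rectangle $\sA$ of Lemma \ref{Markov}. Its two neighbors are the images of the adjacent rectangles, and all other pieces lie in $\Phi(\sC)$. So by \eqref{pull} and Lemma \ref{Markov}, up to errors $\Ot(\ell^{-1/8})$ in each line,
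\begin{align*}
S(\sX_j|\sX_1\cdots\sX_{j-1})&=S(\sX_j|\sX_{j-1})\,,\quad2\le j\le k-1\,,\\
S(\sX_k|\sX_1\cdots\sX_{k-1})&=S(\sX_{k-1}\sX_k\sX_1)-S(\sX_{k-1}\sX_1)\,,\\
S(\sX_{k-1}\sX_k\sX_1)&=S(\sX_{k-1}\sX_k)+S(\sX_1|\sX_k)\,.
\end{align*}
Moreover, $S(\sX_{k-1}\sX_1)\approx S(\sX_{k-1})+S(\sX_1)$ by Lemma \ref{A0}. The chain rule now yields
\[
S(\sX)=\sum_{j=1}^k\big[S(\sX_{j-1}\sX_j)-S(\sX_j)\big]+\Ot(k\ell^{-1/8})\,.
\]
We insert this into \eqref{collar} and apply Lemma \ref{arc} to every arc of length $\ell$ or $2\ell$. Both $k\ell^{-1/8}$ and $k(\ell/L)^{3/2}$ are of the order $L^{-1/26}$. Consequently,
\be\label{sum}
S[\Gamma]=\frac k2\big[\mathcal I(0,2\ell)-\mathcal I(0,\ell)\big]+\Ot(L^{-1/26})\,.
\ee

\underline{Step 3: the coefficient.} Let $f(R)$ be the entropy of a disk with perimeter $R$. The main term in \eqref{sum} depends on $\Gamma$ only through its length. Hence
\be\label{circle}
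S[\Gamma]=f(|\Gamma|)+\OO(L^{-1/30})\,.
\ee
Now use \eqref{sum}, with $L=R$ and one and the same $\ell$, for the circles with perimeters $R$, $2R$, and $3R$. This gives
\[
f(2R)=2f(R)+\OO(R^{-1/30})\,,\qquad f(3R)=3f(R)+\OO(R^{-1/30})\,.
\]
By the first relation the continuous functions $f(2^jR)/(2^jR)$ converge locally uniformly, as $j\to\infty$, to a function $\varsigma(R)$, and
\[
f(R)=\varsigma(R)R+\OO(R^{-1/30})\,.
\]
Both relations together show $\varsigma(2R)=\varsigma(3R)=\varsigma(R)$. The numbers $2^i3^j$ with $i,j\in\Z$ are dense in $(0,\infty)$. So the continuous function $\varsigma$ is a constant, which we call $\sigma(\lambda)$. Together with \eqref{add} and \eqref{circle} this proves \eqref{maineq}.

The value of $\sigma(0)$ follows by comparison with \eqref{LSS}. For a fixed disk $\L$ we have $\|W^\lambda-W^{\lambda'}\|_{L\L}\le CLw|\lambda-\lambda'|$. Proposition \ref{response}(a) and \eqref{maineq} therefore give
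\[
|\sigma(\lambda)-\sigma(\lambda')|\le Cw^3|\lambda-\lambda'|+C/L\,.
\]
Choosing $L$ of the order $1/|\lambda-\lambda'|$ proves \eqref{modulus}. Since $\sigma(0)>0$, the function $\sigma$ is positive if $\lambda_0$ is small enough. \qed

\section{On the scope of the result}

The exponent $1/30$ is a product of the method. The curvature expansion of \cite{GTV} suggests that the true error is $\OO(1/L)$. Some smoothness of $\p\L$ should be needed, since numerical results show that corners produce constant terms already for the ideal gas \cite{RS2}.

Three extensions are not covered here. The proof uses strong subadditivity throughout and so gives nothing for R\'enyi indices other than one. The construction in Section \ref{sec:gs} does not include the Coulomb potential. Finally, fractional fillings cannot be reached by weak coupling. For them one expects $\gamma>0$, and the comparison with the ideal gas in Lemma \ref{Markov} must then fail.

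\begin{appendix}

\section{Estimates for the frame}\label{app:frame}

\subsection{Proof of Lemma \ref{frame}}

Magnetic lattice translations permute the $g_{x,p}$ up to phases. So it suffices to consider $y=(0,p,j)$. For a Schwartz function $f$ put $\varrho_f(d):=\sum_{p'}|\langle g_{d,p'}|f\rangle|$. We will choose $\epsilon_y$ and $f_y$ such that
\[
(|{\rm H}-\mu|-\epsilon_y)\varphi_y=\epsilon_y{\rm P}_jf_y\,.
\]
Expanding $f_y$ in the frame $(g_{x,p})$ then gives the claimed representation with $\varrho:=\sup_y\varrho_{f_y}$. There are three groups of labels with $f_y\ne0$. We make the contribution of each to $\sum_d(2+|d|)\varrho(d)$ at most $1/16$.

For $j=\infty$ we take $\epsilon_y:=\langle p\rangle^2$. The function $f^p:=\langle p\rangle^{-2}({\rm H}-\mu-\langle p\rangle^2)g_{0,p}$ is the product of $\e^{\ii p\cdot q}$ and a function supported in $(-1,1)^2$ which, with all its derivatives, is $\OO(\langle p\rangle^{-1})$. So $\varrho_{f^p}(d)\le C\langle p\rangle^{-1}$ for $|d|\le2$, and it vanishes otherwise. This bound does not involve $n$. The first group consists of the labels with $\|p\|>p_0$ for a large $p_0$, and there we take $f_y:=f^p$.

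For the finitely many $p$ with $\|p\|\le p_0$ we take $f_y:={\rm P}_\infty f^p$. A metaplectic transformation turns ${\rm H}$ into a harmonic oscillator in one of two variables, and Hermite expansions converge in Schwartz space. Hence ${\rm P}_\infty f^p\to0$ in Schwartz space as $n\to\infty$. Since $f\mapsto\sum_d(2+|d|)\varrho_f(d)$ is a continuous norm on this space, a large $n$ takes care of the second group.

Now let $j\le n$. For $\|p\|>p_1$ we take $\epsilon_y:=\langle p\rangle^2$ and $f_y:=(|2j+1-\mu|/\epsilon_y-1)\varphi_y$. Then $\varrho_{f_y}(d)\le C\e^{-|d|}\langle p\rangle^{-1}$ by \eqref{decay} and the sentence following it. So a large $p_1$ takes care of the third group. For $\|p\|\le p_1$ we take $\epsilon_y:=|2j+1-\mu|>0$ and $f_y:=0$.

Altogether $\sum_d(2+|d|)\varrho(d)\le3/16$ and $\varrho(d)\le C\e^{-|d|}$. By dominated convergence the claim holds for small $\beta$. \qed

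\subsection{Proof of Lemma \ref{lift}}

With $g_i:=g_{x_i,p_i}$, the frame expansion reads
\[
\WW_x=\sum\mathsf m_{13}\,a^*(g_1)a(g_3)+\frac12\sum\mathsf u_{1234}\,a^*(g_1)a^*(g_2)a(g_4)a(g_3)\,.
\]
Only sites with $|x_i-x|\le C$ occur, and integration by parts gives
\[
|\mathsf m_{13}|\le C\|W_x\|\langle p_3\rangle^2\langle p_1-p_3\rangle^{-4}\,,\qquad
|\mathsf u_{1234}|\le C\|W_x\|\langle p_1-p_3\rangle^{-4}\langle p_2-p_4\rangle^{-4}\,.
\]
The field operators have the lifts
\begin{align*}
a^*(g_i)^\sharp&=\sum_{j>\nu}\theta_{(x_i,p_i,j)}+\sum_{y\text{ hole}}\langle\varphi_y|g_i\rangle\,\p_y\,,\\
a(g_i)^\sharp&=\sum_{y\text{ particle}}\langle g_i|\varphi_y\rangle\,\p_y+\sum_{z\text{ hole}}\langle g_i|\varphi_z\rangle\,\theta_z\,.
\end{align*}
We insert them and move all derivatives to the right. This produces only contractions between holes. The spatial decay in \eqref{Xi} follows from \eqref{decay}.

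It remains to sum over the momenta. Every coefficient involving a hole decays faster than any power, both in $p_i$ and in the momentum of the hole. So each of $p_3,p_4$ is either summed against such a coefficient or tied by \eqref{decay} to the fixed momentum of a particle derivative. The momenta $p_1,p_2$ are tied to $p_3,p_4$ by the summable factors $\langle\cdot\rangle^{-4}$.

The factor $\langle p_3\rangle^2\le2\langle p_1\rangle^2\langle p_1-p_3\rangle^2$ in the one-particle term is absorbed whenever a hole is present. Otherwise $k=r=1$, and it yields $\epsilon_{y_1}$. Finally, every term contains at most two particle derivatives. We list them first. All further derivatives then refer to holes and carry a factor $\epsilon_{y_i}^{-2}$. \qed

\section{Proof of Lemma \ref{bend}}\label{app:bend}

\subsection{Extension of the coordinates}

The normal displacement $\eta(s,t)$ in \eqref{chart} solves $\eta-\kappa\eta^2/2=t$. Hence
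\[
\p_t\Phi_\kappa=\frac{\mathbf n}{1-\kappa\eta}\,,\qquad
\p_s\Phi_\kappa=(1-\kappa\eta)\gamma'+\frac{\kappa'\eta^2}{2(1-\kappa\eta)}\,\mathbf n\,.
\]
So $\det\nabla\Phi_\kappa=1$, and $\|\nabla\Phi_\kappa-1\|_{\mathsf C^8}\le C\varepsilon$ on $[-4R,4R]^2$.

Write $\Phi_\kappa(s,t)=(s',t')$. For small $\varepsilon$ we may use $(s,t')$ as coordinates. The form $(s'-s)\,\dd t'+(t-t')\,\dd s$ is closed because $\Phi_\kappa$ preserves the area. So there is a generating function $G(s,t')$ on $[-3R,3R]^2$ with $G(0)=0$ and
\be\label{gen}
s'=s+\p_{t'}G\,,\qquad t=t'+\p_sG\,.
\ee
It satisfies $|G|\le C\varepsilon R^2$ and $|\nabla G|\le C\varepsilon R$, and its derivatives of orders $2$ to $10$ are $\OO(\varepsilon)$. These bounds survive multiplication by a cutoff at scale $R$ which equals $1$ on $[-5R/2,5R/2]^2$ and is supported in $(-3R,3R)^2$. With the truncated $G$, \eqref{gen} defines a smooth area-preserving diffeomorphism $\Phi$ of $\R^2$. It equals $\Phi_\kappa$ on $[-2R,2R]^2$ and the identity outside a compact set, and $\|\nabla\Phi-1\|_{\mathsf C^8}\le C\varepsilon$.

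\subsection{Transformation of the Hamiltonian}

The vector field $\mathbf A-(\nabla\Phi)^{\sf T}\mathbf A\circ\Phi$ is curl-free and compactly supported. So it is the gradient of a compactly supported function $\vartheta$. The unitary operator ${\rm U}f:=\e^{\ii\vartheta}f\circ\Phi$ maps ${\rm L}^2(\Phi(E))$ onto ${\rm L}^2(E)$ and satisfies $\Pi{\rm U}=(\nabla\Phi)^{\sf T}{\rm U}\Pi$. Therefore
\[
{\rm UHU}^*={\rm H}+\Pi\cdot m\,\Pi\,,\qquad m:=\big((\nabla\Phi)^{\sf T}\nabla\Phi\big)^{-1}-1\,.
\]
Since ${\rm U}$ acts trivially outside a bounded set, it has a second quantization $\mathbb U$ on $\mathcal H$.

Consider a unit vector whose one-particle density operator ${\rm G}$ differs from ${\rm P}$ by an operator with Schwartz-class kernel. Its energy $\langle\HH_0\rangle$ equals $\tr({\rm H}-\mu)({\rm G}-{\rm P})$. The finite linear combinations of the vectors $c_M^*\Omega$ have this property and make up a form core. Their images under $\mathbb U$ and $\mathbb U^*$ have it as well, because ${\rm UPU}^*-{\rm P}$ and ${\rm U}^*{\rm PU}-{\rm P}$ have Schwartz-class kernels. So on this core $\mathbb U\HH_0\mathbb U^*$ equals $\HH((m,0))$ plus a constant, and a similar identity holds for $\mathbb U^*\HH_0\mathbb U$. Thus $\mathbb U$ preserves the form domain, and the identity extends to it.

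Once the cutoff in \eqref{HR} equals $1$ wherever $\Phi$ differs from the identity, conjugation with $\mathbb U$ replaces the pair potential by $\lambda v(\Phi(q)-\Phi(q'))$. Define
\[
V^\kappa:=\big(m,\ \lambda v(\Phi(q)-\Phi(q'))-\lambda v(q-q')\big)\,.
\]
Then $\|V^\kappa\|_\infty\le C\varepsilon$. By the uniqueness of the ground states, $\mathbb U$ maps the ground state without $V^\kappa$ to the one with $V^\kappa$. Removing the cutoff gives \eqref{pull}.

Finally, $m$ and $v(\Phi(q)-\Phi(q'))$ do not change if $\Phi$ is followed by a rigid motion, because $v$ is radial. For the sites $x=(s,t)$ in question, $V_x^\kappa$ can therefore be computed from \eqref{chart} with the curve normalized at $s$ instead of $0$. It then depends only on $\kappa$ on $[s-2r_0-1,s+2r_0+1]$. The function $\tau\mapsto V_x^{\tau\kappa}$ vanishes at $\tau=0$. Since $|t|\le200w$, its first two derivatives on $[0,1]$ are $\Ot(\varkappa_x)$ and $\Ot(\varkappa_x^2)$. Its derivative at $\tau=0$ is linear in $\kappa$, and we call it $\mathcal L_x\kappa$. Taylor's formula gives \eqref{linear}. \qed

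\end{appendix}

\end{document}
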